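\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{Quest}{Question}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}[remark]{Example}

\newcommand{\spin}{\mathfrak{s}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HMt}{\check{\mathit{HM}}}
\newcommand{\HMred}{\mathit{HM}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\CS}{\mathrm{CS}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\SF}{\mathrm{sf}}
\newcommand{\Tr}{\mathrm{Tr}\,}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Hess}{\mathcal{H}}
\newcommand{\im}{\mathrm{Im}\,}

\begin{document}

\title[Short geodesics and Floer homology]{Short geodesics, theta functions and the Floer homology of hyperbolic three-manifolds}
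\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the monopole Floer homology of an arbitrary hyperbolic rational homology three-sphere from its closed geodesics, up to an error which is linear in the size of the manifold. To each short geodesic we attach the phase of a Jacobi theta function, and we combine these phases with the linking matrix of the short geodesics into a function of finitely many real variables. The graded Floer module is approximated by the persistent homology of this function, and the Fr\o yshov invariant by its minimax value. Up to the error term, this answers a question of Lin and Lipnowski, who treated the manifolds with no irreducible Seiberg-Witten solutions. As applications, we bound reduced Floer homology from below in terms of geodesics, and we relate the knot Floer homology of a hyperbolic knot to the shape of its cusp.
\end{abstract}
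\maketitle

\section*{Introduction}

By Mostow rigidity the geometry of a closed hyperbolic three-manifold is a topological invariant, and it is a long-standing problem to read Floer homology from it. Lin and Lipnowski singled out the following case \cite[Question 2]{LL2}.

\begin{Quest}
Is there an explicit expression for the Fr\o yshov invariant $h(Y,\spin)$ of a hyperbolic rational homology sphere in terms of its geometry?
\end{Quest}

They gave one for \emph{minimal} hyperbolic $L$-spaces, on which the Seiberg-Witten equations have no irreducible solutions. There $h$ is a combination of eta invariants, which the Selberg trace formula converts into a sum over closed geodesics. Their later computations for manifolds with $b_1>0$ \cite{LL3} also rest on the spectral criterion of \cite{LL1} for excluding irreducible solutions. When such solutions are allowed, the known results are upper bounds: Lin \cite{Lin} bounds $|h|$ in terms of the volume, the injectivity radius and the first eigenvalue on coexact $1$-forms.

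In this paper we give a formula which holds for every hyperbolic rational homology sphere, and which computes the whole Floer module up to a controlled error.

Fix a small $\varepsilon>0$ and call a primitive closed geodesic \emph{short} if its length is less than $\varepsilon$. Let $\gamma_1,\dots,\gamma_k$ be the short geodesics of $Y$, oriented arbitrarily. We use two kinds of data.
\begin{itemize}
\item \emph{Spin$^c$ complex lengths.} As in \cite[Section 2]{LL2}, the flat connection of a spin$^c$ structure $\spin$ lifts a geodesic $\gamma$ to a matrix with eigenvalues $e^{2\pi i\varphi}e^{\pm(\ell+i\theta)/2}$. Here $\ell$ is the length, $\theta$ is the rotation angle (positive for a right-handed screw) and $\varphi\in\R/\ZZ$ is the twisting. Put $q^{1/2}=e^{-(\ell+i\theta)/2}$ and
\[
\vartheta_\gamma(x)=\sum_{n\in\ZZ}(-1)^nq^{n^2/2}e^{2\pi inx}=\prod_{j\geq1}(1-q^j)(1-e^{2\pi ix}q^{j-\frac12})(1-e^{-2\pi ix}q^{j-\frac12}).
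\]
For real $x$ we set $r_\gamma(x)=-\frac1\pi\arg\vartheta_\gamma(x)$, where $\arg$ is the sum of the principal arguments of the factors. This is an even real analytic function of period $1$.
\item \emph{Linking numbers.} For $i\neq j$ let $\Lambda_{ij}=\mathrm{lk}(\gamma_i,\gamma_j)\in\mathbb{Q}$. Let $\Lambda_{ii}\in\R$ be the self-linking number of $\gamma_i$ for the framing by parallel transport. That is, $\Lambda_{ii}=\mathrm{lk}(\gamma_i,\gamma_i')-\theta'/2\pi$, where $\gamma_i'$ is a push-off along a normal field which turns by $\theta'$ relative to a parallel one.
\end{itemize}
From these we form the function
\begin{equation}\label{defW}
W(y)=\sum_{i=1}^k r_{\gamma_i}\big(\varphi_i+(\Lambda y)_i\big)-\langle\Lambda y,y\rangle,\qquad y\in V=\R^k/\ker\Lambda.
\end{equation}
It is a bounded perturbation of a nondegenerate quadratic form. Fix a field $\F$. As $t$ decreases, the groups $H_*(V,\{W>t\};\F)$ form a persistence module. Its barcode consists of finitely many bounded intervals and one half-line, whose endpoint is the minimax value $\operatorname{minmax}W$. This value is $\max W$ if $\Lambda$ is positive definite, and $\min W$ if $\Lambda$ is negative definite.

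Floer homology has a barcode as well. The graded $\F[U]$-module $\HMt_*(Y,\spin;\F)$ is the sum of an infinite tower starting in degree $-2h(Y,\spin)$ and of finite cyclic modules, which make up the reduced group $\HMred(Y,\spin)$. We record the tower by the half-line $[-2h,\infty)$, and a cyclic summand of dimension $n$ starting in degree $a$ by the interval $[a,a+2n)$.

Two barcodes are \emph{$\delta$-close} if, after discarding some intervals of length at most $2\delta$, they can be matched so that corresponding endpoints differ by at most $\delta$. We measure the size of $Y$ by
\[
\V(Y)=\vol(Y)+\sum_{i=1}^k\log\frac1{\ell(\gamma_i)}.
\]

\begin{mainthm}\label{main}
For every sufficiently small $\varepsilon>0$ there is a constant $C$ with the following property. For every closed oriented hyperbolic rational homology sphere $Y$, every spin$^c$ structure $\spin$ and every field $\F$, the barcode of $\HMt_*(Y,\spin;\F)$ is $C\,\V(Y)$-close to the barcode of $W$. In particular,
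\[
\big|\,2h(Y,\spin)+\operatorname{minmax}W\,\big|\leq C\,\V(Y).
\]
\end{mainthm}

There is no hypothesis on the spectrum, the injectivity radius or the solutions of the Seiberg-Witten equations. The oscillation of $r_\gamma$ can be of order $\ell^{-1/2}$ (Example \ref{parabola}), so the main term can be exponentially larger than the error.

The value $W(0)$ agrees, up to the same error, with the combination of eta invariants which gives $-2h$ for minimal $L$-spaces in \cite{LL2}. Thus the large-scale effect of the irreducible solutions is to replace evaluation at $y=0$ by a minimax. This effect is governed by linking numbers, which do not appear in the length spectrum.

\begin{remark}
The theorem is a large-scale statement. It does not determine $h$ exactly, and it does not see short cyclic summands. We do not evaluate $C$, and we do not know whether $\V(Y)$ can be replaced by $\vol(Y)$.
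\end{remark}

The bounded intervals in the barcode of $W$ force Floer homology to be large. Let $O_\gamma=\max r_\gamma-\min r_\gamma$, which depends only on the complex length of $\gamma$.

\begin{maincor}\label{reduced}
There is a constant $C=C(\varepsilon)$ such that the following holds. If a short geodesic $\gamma=\gamma_i$ satisfies $O_\gamma\geq C\big(\V(Y)+\sum_{j\neq i}O_{\gamma_j}\big)$, then for every spin$^c$ structure
\[
\dim_\F\HMred(Y,\spin)\geq\tfrac1{16}\,O_\gamma\big(|\Lambda_{ii}|\,O_\gamma-6\big).
\]
In particular, if $Y$ is an $L$-space then $|\Lambda_{ii}|\leq6/O_\gamma$.
\end{maincor}

Our second application concerns a hyperbolic knot $K\subset S^3$. Let $N$ be the real number for which $N\mu+\lambda$ is orthogonal to the meridian $\mu$ on the cusp torus, $\lambda$ being the Seifert longitude. Up to sign this is the \emph{natural slope} of Davies, Juh\'asz, Lackenby and Toma\v sev \cite{DJLT}, who showed that it approximates twice the signature. After mirroring we may assume $N\geq0$. Let $V_i(K)$ be the concordance invariants from knot Floer homology \cite{Ras,NW}, let $g_4(K)$ be the smooth slice genus, and let $\vol(K)$ be the volume of the complement.

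\begin{maincor}\label{knots}
For every $\varepsilon_1>0$ there is $C$ such that, if $N\geq 0$ and $S^3\setminus K$ has no closed geodesic shorter than $\varepsilon_1$, then
\[
\Big|V_i(K)-\frac{\max(N-2i,0)^2}{8N}\Big|\leq C\,\vol(K)\qquad\text{for all }i\geq0,
\]
the fraction being $0$ if $N=0$. Consequently $g_4(K)\geq N/2-\sqrt{2CN\vol(K)}$.
\end{maincor}

The leading term $N/2$ is twice the one given by the signature in \cite{DJLT}.

Let us describe the proof. The grading of a solution plus $1/2\pi^2$ times its action is, up to $O(\V)$, a combination of eta invariants. Taubes \cite{Tau} used a relation of this kind between spectral flow and the Chern-Simons functional in a different regime. The trace formula reduces the eta invariants to the contributions of the short geodesics, and the Dirac and signature contributions assemble into the triple product above. We then perturb the Chern-Simons-Dirac functional by exactly this function of the holonomies. The perturbation is large, but its gradient is bounded pointwise. Afterwards the grading is a decreasing linear function of the action up to $O(\V)$. Equivariant localization then reduces the computation to the reducible locus, where the functional is equivalent to $W$.

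Several ingredients come from elsewhere. Holonomy perturbations go back to Floer, minimax values of functions quadratic at infinity to Viterbo \cite{Vit}, and the action filtration in monopole Floer homology is studied in \cite{Ngu}. The shape of the answer resembles N\'emethi's lattice cohomology of plumbed manifolds \cite{Nem}. Correction terms from short geodesics appear, additively, in the signature formula of \cite{DJLT}.

\medskip
\textit{Conventions.} The letters $c,C$ and the symbol $O(\cdot)$ involve positive constants which depend only on $\varepsilon$. We write $\V=\V(Y)$. It is bounded below and $k\leq C\V$, so bounded errors and errors $O(k)$ are $O(\V)$. Homology has coefficients in $\F$.

\medskip
\textit{Plan of the paper.} Section \ref{background} collects background on barcodes and Floer theory. Section \ref{tubes} treats Margulis tubes and the functions $r_\gamma$, and Section \ref{eta} relates these to eta invariants. Section \ref{gradings} introduces the perturbation and estimates gradings. Theorem \ref{main} is proved in Section \ref{proofmain}, and the corollaries in Section \ref{applications}.

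\section{Background on barcodes and Floer homology}\label{background}

\subsection{Functions quadratic at infinity}
A persistence module is a family of vector spaces $P(t)$, $t\in\R$, with compatible maps $P(t)\to P(t')$ for $t'\leq t$. Two modules are \emph{$\delta$-interleaved} if there are natural maps $P(t)\to P'(t-\delta)$ and $P'(t)\to P(t-\delta)$ whose composites are the structure maps. By the stability theorem \cite{BL}, $\delta$-interleaved modules with finite dimensional terms have $\delta$-close barcodes.

For a function $\Phi$ on a Euclidean space $E$ put $P_\Phi(t)=H_*(E,\{\Phi>t\})$, summed over all degrees. If $\sup|\Phi-\Phi'|\leq\delta$, then $P_\Phi$ and $P_{\Phi'}$ are $\delta$-interleaved. The module $P_\Phi$ is unchanged by a diffeomorphism of $E$. By the K\"unneth formula, it is also unchanged by adding a nondegenerate quadratic form in new variables. The next lemma is standard in the theory of generating functions \cite{Vit}.

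\begin{lemma}\label{generating}
Let $Q(v)=\frac12\langle Av,v\rangle$ be a nondegenerate quadratic form on $E$.
\begin{enumerate}
\item Let $f_0,f_1$ be smooth and bounded, with $|\nabla f_i|\leq L$. If $|f_0-f_1|\leq\delta$ on $\{|Av|\leq L+1\}$, then $P_{Q+f_0}$ and $P_{Q+f_1}$ are $\delta$-interleaved.
\item Let $x:E\to\R^k$ be linear and let $F:\R^k\to\R$ be smooth and bounded, with bounded gradient. Then $P_{Q+F\circ x}$ depends only on $F$ and the matrix $\Sigma=xA^{-1}x^T$. If $\Sigma_n\to\Sigma$, the corresponding modules are $\delta_n$-interleaved with $\delta_n\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\Phi_t=Q+(1-t)f_0+tf_1$. Choose a cutoff $\chi$ which vanishes on $\{|Av|\leq L+\frac12\}$ and equals $1$ outside $\{|Av|\leq L+1\}$. The vector field $-\chi(f_1-f_0)\nabla\Phi_t/|\nabla\Phi_t|^2$ is bounded, and along its flow $\frac{d}{dt}\Phi_t=(1-\chi)(f_1-f_0)$. So $\Phi_1$, composed with the time one map, is within $\delta$ of $\Phi_0$.

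(2) On $E\times\R^k\times\R^k$ consider $\Theta=Q(v)+\langle\xi-x(v),y\rangle+F(\xi)$. Substituting $\xi=x(v)+u$ gives
\[
\Theta=Q(v)+F(x(v))+\Big\langle u,\;y+\int_0^1\nabla F(x(v)+tu)\,dt\Big\rangle,
\]
so $P_\Theta\cong P_{Q+F\circ x}$. Completing the square in $v$ and substituting $\xi=u+\frac12\Sigma y$ gives instead
\[
\Theta=Q(v-A^{-1}x^Ty)+\langle u,y\rangle+F(u+\tfrac12\Sigma y).
\]
This proves the first claim. The second follows by applying (1) to $\langle u,y\rangle+F(u+\frac12\Sigma y)$.
\end{proof}

\subsection{Gradings}
We follow \cite{KM}; in particular Clifford multiplication $\mathrm{cl}$ satisfies $\mathrm{cl}(e_1)\mathrm{cl}(e_2)\mathrm{cl}(e_3)=1$ on an oriented orthonormal frame. Let $B_0$ be the spin$^c$ connection with flat determinant and $D$ its Dirac operator. Any other spin$^c$ connection is $B_0+ib$ for a real $1$-form $b$, with Dirac operator $D_b=D+i\,\mathrm{cl}(b)$. The Chern-Simons-Dirac functional is
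\[
\mathcal L(b,\psi)=\CS(b)+\frac12\int_Y\langle D_b\psi,\psi\rangle,\qquad \CS(b)=\frac12\int_Yb\wedge db.
\]
It is gauge invariant because $b_1(Y)=0$. Its extended Hessian \cite[Section 12.3]{KM} acts on the real vector space $\Omega^1\oplus\Omega^0\oplus\Gamma(S)$. It has the form
\[
\Hess(b,\psi)=\begin{pmatrix}\ast d&d\\ d^*&0\end{pmatrix}\oplus D_b\;+\;(\text{a bundle endomorphism of norm at most }C|\psi|).
\]
The eta invariant of the first summand is that of $\ast d$ on coexact forms, and we denote it by $\eta(\ast d)$.

For self-adjoint elliptic operators which differ by a bounded operator, let $\SF(P,P')$ be the net number of eigenvalues moving upwards through zero along the segment from $P$ to $P'$. It is additive. Let $\#(P,K)$ be the number of eigenvalues of $P$ in $[-K,K]$. By the min-max principle,
\begin{equation}\label{sfbound}
|\SF(P,P')|\leq\min\big\{\#(P,\|P'-P\|),\ \mathrm{rank}(P'-P)\big\}.
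\end{equation}

We identify a perturbation $\q$ with the function that it adds to $\mathcal L$, and write $\mathcal L_\q=\mathcal L+\q$. Let $\mathfrak a$ be a nondegenerate critical point of $\mathcal L_\q$, with extended Hessian $\Hess_\q(\mathfrak a)$. Let $\gr(\mathfrak a)$ be its absolute grading; if $\mathfrak a$ is reducible, we mean the grading of the first boundary-stable point over it. Relative gradings are spectral flows, and the grading of $(B_0,0)$ is given by the index theorem (\cite[Sections 14.4 and 28.3]{KM}, \cite[Appendix A]{CGS}, \cite[Proposition 1.1]{LL2}). Hence
\begin{equation}\label{grading}
\gr(\mathfrak a)=\tfrac14\eta(\ast d)-\eta(D)-\SF\big(\Hess(0,0),\Hess_\q(\mathfrak a)\big)+O(1+\dim\ker D).
\end{equation}
Sign conventions for the Dirac operator vary; here $-\eta(D)$ plays the role of $\eta_{\mathrm{Dir}}$ in \cite{LL2}. The index theorem \cite{APS} on $[0,1]\times Y$ also gives
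\begin{equation}\label{aps}
\eta(D_b)-\eta(D)=\SF\big(\Hess(0,0),\Hess(b,0)\big)-\frac{\CS(b)}{2\pi^2}+O(\dim\ker D+\dim\ker D_b).
\end{equation}
The spectral flow here is twice the complex spectral flow from $D$ to $D_b$.

\subsection{Finite dimensional approximation}
Let $\mathcal P$ be a large Banach space of perturbations generated by cylinder functions \cite[Section 11.6]{KM}. It can be chosen to contain any given cylinder function. We enlarge the weights defining its norm so that convergence in $\mathcal P$ implies uniform convergence of the perturbations, their gradients and their Hessians (as operators on $L^2$), both on bounded sets and on the whole reducible locus. Let $E_\lambda$ be the span of the coexact eigenforms of $\ast d$ with eigenvalue at most $\lambda$ in absolute value.

We use the following description of Floer homology, due to Lidman and Manolescu \cite[Theorem 1.2.1 and Chapters 6--9]{LM} and based on \cite{Man}.

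\begin{thm}\label{LMthm}
Let $\q\in\mathcal P$ be generic. For $\lambda$ in a sequence tending to infinity, the finite dimensional approximation to the downward flow of $\mathcal L_\q$, on a fixed large ball in the Coulomb slice, has an $S^1$-equivariant Conley index $X$ with the following properties.
\begin{enumerate}
\item After a shift of degrees, $\widetilde H^{S^1}_*(X)\cong\HMt_*(Y,\spin)$ as graded $\F[U]$-modules.
\item The stationary orbits are hyperbolic. They correspond bijectively to the finitely many critical points $\mathfrak a$ of $\mathcal L_\q$ modulo gauge, and converge to them as $\lambda\to\infty$. The flow has an invariant Lyapunov function $\mathcal L_{\q,\lambda}$ which converges uniformly to $\mathcal L_\q$.
\item The index of the orbit corresponding to $\mathfrak a$ is $S^1_+\wedge S^n$ if $\mathfrak a$ is irreducible, and $(\R^p\oplus\C^{p'})^+$ if it is reducible. After the shift, $n$ (respectively $p+2p'$) equals $\gr(\mathfrak a)$.
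\item On the fixed point set the flow is the downward gradient flow of $\mathcal L_\q|_{E_\lambda}$.
\end{enumerate}
\end{thm}

\section{Margulis tubes and theta functions}\label{tubes}

\subsection{Geometry of the tubes}
Fix a Margulis number $\mu_0$. The Margulis tube $T_\gamma$ of a short geodesic consists of the points moved at most $\mu_0$ by a nontrivial power of $\gamma$. These tubes are embedded and disjoint. In cylindrical coordinates $(\rho,\alpha,z)$ the metric is $d\rho^2+\sinh^2\!\rho\,d\alpha^2+\cosh^2\!\rho\,dz^2$, and $T_\gamma=\{\rho\leq R\}$. Set
\[
T_\gamma(j)=\{\rho\leq R-j\},\qquad m=m_\gamma=e^R,\qquad A=A_\gamma=\ell m^2.
\]
The element $\gamma^n$ moves a point at radius $\rho$ by a distance $d$ with
\begin{equation}\label{displacement}
\sinh^2(d/2)=\cosh^2\!\rho\,\sinh^2(n\ell/2)+\sinh^2\!\rho\,\sin^2(n\theta/2).
\end{equation}
Taking $\rho=R$, we find that
\begin{equation}\label{separation}
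\text{every nonzero vector of the lattice }2\pi i\ZZ+(\ell+i\theta)\ZZ\text{ has length at least }c/m.
\end{equation}
This lattice has covolume $2\pi\ell$, so $A\geq c$. Hence $R\geq10$ if $\varepsilon$ is small, which we assume. Then $A$ is comparable to $\vol(T_\gamma)$ and to the area of $\partial T_\gamma$, and so $\sum A_\gamma\leq C\vol(Y)$.

By (\ref{displacement}) we can also fix $\delta\in(0,\min(\varepsilon,1))$, depending only on $\varepsilon$, with the following property. If $g\in\pi_1(Y)\setminus\{1\}$ moves a point of $\mathbb H^3$ by at most $\delta$, then the point lies in a lift of some $T_\gamma(2)$, and $g$ preserves this lift.

\begin{lemma}\label{count}
Let $P$ be $\ast d$ on coexact forms, $D_b$ or $\Hess(b,0)$, where $|db|\leq K_0$. Then $\#(P,K)\leq C_{K_0}(1+K)^3\,\V$.
\end{lemma}

\begin{proof}
We first cover $Y$ by $O(\V)$ balls of radius $\frac12$. Outside the tubes the injectivity radius is at least $c$, so $O(\vol(Y))$ balls suffice there. The torus $\partial T_\gamma$ is covered by $O(A)$ discs of radius $\frac1{10}$. Being connected, it is covered by $O(1+A/t)$ discs of radius $t$ for any $t\geq\frac1{10}$. Radial projection to depth $j$ multiplies lengths by at most $2e^{-j}$, so the shell between depths $j$ and $j+1$ is covered by $O(1+Ae^{-j})$ balls. The tube therefore needs $O(R+A)$ balls, and $2R=\log A+\log(1/\ell)$.

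It follows that $\int_Y\vol(B(x,1))^{-1}dx\leq C\V$. For $t\leq1$, the Li-Yau estimate \cite{LY} and volume comparison bound the scalar heat kernel on the diagonal by $Ct^{-3/2}/\vol(B(x,1))$. So the scalar heat trace is at most $Ct^{-3/2}\V$. The operators $D_b^2$ and $\Hess(b,0)^2$ differ from connection Laplacians by bounded endomorphisms, so by domination \cite{HSU} their heat traces satisfy the same bound with a constant depending on $K_0$. Now take $t=(1+K)^{-2}$. The spectrum of $\ast d$ is part of that of $\Hess(b,0)$.
\end{proof}

\subsection{The phase of the theta function}
Expanding the logarithm of the triple product gives
\begin{equation}\label{series}
r_\gamma(x)=-\frac2\pi\sum_{n\geq1}\frac{\frac14\sin(n\theta)+\cosh(n\ell/2)\sin(n\theta/2)\cos(2\pi nx)}{n\,(\cosh n\ell-\cos n\theta)}.
\end{equation}
The terms with $n\ell>1$ are $O(\ell e^{-n\ell/2})$, so their sum is $O(1)$.

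\begin{example}\label{parabola}
Suppose $2\pi i/(\ell+i\theta)=N+iy$ with $y\geq1$, so that $\ell=2\pi y/(N^2+y^2)$. By Poisson summation, $\vartheta_\gamma(x)$ is a constant of bounded argument times $\sum_n e^{\pi i(N+iy)(x-\frac12-n)^2}$. The product formula for this sum gives $r_\gamma(x)=-N(x-\frac12)^2+O(1)$ on $[0,1]$.
\end{example}

The next lemma will make our perturbation pointwise bounded.

\begin{lemma}\label{variation}
The total variation of $r_\gamma$ on any interval of length $s=A/m$ is $O(A)$. Hence there is a smooth function $\tilde r_\gamma$ of period $1$ with
\[
|\tilde r_\gamma-r_\gamma|\leq CA,\qquad|\tilde r_\gamma'|\leq Cm.
\]
Moreover $\sup|r_\gamma|\leq Cm$.
\end{lemma}

\begin{proof}
Put $\tau=i(\ell+i\theta)/2\pi$ and $\Gamma=\ZZ+\tau\ZZ$. The entire function $\vartheta_\gamma$ has simple zeros on $\frac\tau2+\Gamma$ and no others. The function $\mathcal G(z)=\log|\vartheta_\gamma(z)|-\pi(\im z)^2/\im\tau$ is $\Gamma$-periodic, and it is a Green function of $\C/\Gamma$. So if $k_t$ is the heat kernel of this torus based at the origin,
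\[
\mathcal G(z)=\text{const}-2\pi\int_0^\infty\Big(k_t(z-\tfrac\tau2)-\frac1{\im\tau}\Big)dt.
\]
By the Cauchy-Riemann equations, $r_\gamma'=\frac1\pi\partial_y\mathcal G$ on the real axis. We split the integral at $t=s^2$.

The dual lattice $\Gamma^*$ is $\Gamma$ rotated and scaled by $2\pi/\ell$. By (\ref{separation}) its nonzero vectors have length at least $c/(m\ell)=c/s$. The Fourier series of $k_t$ then gives $k_t\leq C/\ell$ for $t\geq s^2$, and
\[
\int_{s^2}^\infty|\nabla k_t|\,dt\leq\frac C\ell\sum_{\xi\in\Gamma^*\setminus0}\frac{e^{-4\pi^2s^2|\xi|^2}}{|\xi|}\leq\frac{Cs}\ell=Cm.
\]
For $t\leq s^2$ we write $k_t$ as a sum of Gaussians and integrate in $t$. Altogether
\[
|r_\gamma'(x)|\leq Cm+\frac1\pi\sum_{p\in\frac\tau2+\Gamma}\frac{|\im p|}{|x-p|^2}\,e^{-|x-p|^2/4s^2}.
\]
Integrate over an interval of length $s$ centered at $x_0$, and use $\int_\R|\im p|\,|x-p|^{-2}dx=\pi$. The result is at most
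\[
Cms+C\sum_pe^{-|x_0-p|^2/8s^2}\leq CA+Cs^2k_{2s^2}(x_0-\tfrac\tau2)\leq CA,
\]
because $s^2/\ell=A$. We obtain $\tilde r_\gamma$ by mollifying $r_\gamma$ at scale $s$.

For the last claim, let $d_n$ be the distance from $n(\ell+i\theta)$ to $2\pi i\ZZ$. If $n\ell\leq1$, the $n$th term of (\ref{series}) is $O(1/nd_n)$. By (\ref{separation}) and a packing argument, the $j$th smallest of the $d_n$ is at least $c\sqrt j/m$. The rearrangement inequality bounds the sum of these terms by $Cm\sum j^{-3/2}$.
\end{proof}

\subsection{Holonomy coordinates}
Let $\beta(\rho)$ be a translate of a fixed smooth function which rises from $0$ to $1$ in the interior of $[R-1,R]$. The closed $2$-form
\[
\omega_\gamma=\frac1{2\pi}\,d\beta\wedge d\alpha
\]
is supported in the outer collar of $T_\gamma$, and $\int a\wedge\omega_\gamma=\oint_\gamma a$ for every closed $1$-form $a$ on $T_\gamma$. The form $\omega_\gamma$ and each of its covariant derivatives are $O(1/m)$. For a $1$-form $b$ on $Y$ put
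\[
x_i(b)=\frac1{2\pi}\int_Yb\wedge\omega_{\gamma_i}.
\]
These quantities are gauge invariant. If $b$ is closed on $T_{\gamma_i}$, then $B_0+ib$ is flat there, with twisting $\varphi_i+x_i(b)$.

If $db_j=\omega_{\gamma_j}$, then
\begin{equation}\label{linking}
\int_Yb_j\wedge\omega_{\gamma_i}=\Lambda_{ij}.
\end{equation}
For $i\neq j$ the left side is $\oint_{\gamma_i}b_j$, which is the linking number. For $i=j$, write $b_i=\beta\,d\alpha/2\pi+a$ on the tube, with $a$ closed. The left side is then $\oint_{\gamma_i}a$. A push-off $\gamma_i'\subset\partial T_{\gamma_i}$ which turns by $\theta'$ has $\mathrm{lk}(\gamma_i,\gamma_i')=\oint_{\gamma_i'}b_i=\theta'/2\pi+\oint_{\gamma_i}a$, as required.

\section{Eta invariants of connections with bounded curvature}\label{eta}

Call $b$ \emph{$K$-bounded} if $db$ and its first $J$ covariant derivatives are bounded pointwise by $K$. Here $J$ is a fixed large integer, which may drop by one in the course of an argument. No bound is imposed on $b$ itself. In this section constants may depend on $K$.

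\begin{prop}\label{etaflat}
Suppose $b$ is $K$-bounded and closed on each $T_{\gamma_i}(1)$. Let $x_i$ be the twisting of $B_0+ib$ along $\gamma_i$. Then
\[
\tfrac14\eta(\ast d)-\eta(D_b)=\sum_ir_{\gamma_i}(x_i)+O(\V).
\]
\end{prop}

\begin{proof}
We adapt the method of \cite[Section 4]{LL2} to connections which are not flat. Let $G$ be a fixed smooth even function supported in $[-\delta,\delta]$ with $G(0)=1$, and put $H(t)=t\,\widehat G(t)/\pi$. Then $\int_0^\infty H(Tt)\,dT/T=\mathrm{sgn}(t)$. Let $P$ be $-D_b$ or the odd signature operator. We will see that $\Tr H(TP)=O(T)$ as $T\to0$. The Mellin transform then gives
\begin{equation}\label{mellin}
\eta(P)=\int_0^1\Tr H(TP)\,\frac{dT}T+\frac1\pi\sum_{t\in\mathrm{Spec}(P)}\mathrm{sgn}(t)\int_{|t|}^\infty\widehat G.
\end{equation}
The last sum is $O(\V)$ by Lemma \ref{count}.

For $T\leq1$ the operator $H(TP)$ has propagation at most $\delta T$. Its kernel at $(p,p')$ depends only on $P$ within that distance of $p$. We expand the trace as a sum over $g\in\pi_1(Y)$, using the kernel on $\mathbb H^3$.

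\emph{The identity term.} We claim that the pointwise trace of the kernel on $\mathbb H^3$ at $(p,p)$ is $O(T)$, so that this term contributes $O(\vol(Y))$ to (\ref{mellin}). This is the cancellation of Bismut and Freed \cite{BF}, and here it follows from symmetry.

For the signature operator the trace vanishes, because $H$ is odd and an orientation-reversing isometry fixing $p$ conjugates $P$ to $-P$. For the Dirac operator, pass to radial gauge around $p$ and dilate by $1/T$. On the ball of radius $2\delta$ the operator becomes $D^{(T)}+iT^2\mathrm{cl}(a)$. Here $D^{(T)}$ is the spin Dirac operator of the space of curvature $-T^2$, and $a$ is a real $1$-form with uniformly bounded derivatives up to order $J$. So the trace is $\pm T^{-3}j(T^2)$, where $j(u)$ is the pointwise trace at $p$ of $H(D^{(T)}+iu\,\mathrm{cl}(a))$.

As before, $j(0)=0$. The quaternionic structure on spinors commutes with $D^{(T)}$ and anticommutes with $i\,\mathrm{cl}(a)$, so $j$ is even. Duhamel's formula for the wave equation and elliptic estimates bound $j''$ uniformly for $|u|\leq1$ and $T\leq1$. Hence $j(T^2)=O(T^4)$, proving the claim.

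\emph{The other terms.} By the choice of $\delta$, a term with $g\neq1$ involves only points over some $T_\gamma(2)$, with $g$ a power of $\gamma$. The connection is flat within distance $\delta$ of these points. So these terms are exactly the orbital integrals which appear in the odd trace formula for flat connections (\cite{Mil,MS}, \cite[Theorems 3.2 and 3.3]{LL2}). They vanish for small $T$. By the computation in \cite[Section 4]{LL2}, the elements $\gamma^{\pm n}$ together contribute
\[
-\frac2\pi\cdot\frac{\sin(n\kappa\theta)\cos(2\pi nx)}{n\,(\cosh n\ell-\cos n\theta)}\,G(n\ell)
\]
to the integral in (\ref{mellin}). Here $(\kappa,x)=(1,0)$ for $\ast d$, and $(\kappa,x)=(\frac12,x_i)$ for $-D_b$. The signs agree because, for both $\ast d$ and $-D_b$, a wave $e^{i\xi z}$ of spin $\pm\kappa$ about the $z$-axis has symbol $\pm\xi$.

The contribution of $\gamma_i$ to $\frac14\eta(\ast d)+\eta(-D_b)$ is therefore the series (\ref{series}) at $x=x_i$, except that the factors $1$ and $\cosh(n\ell/2)$ in the numerator are both replaced by $G(n\ell)$. For $n\ell\leq1$ these factors change by $O(n^2\ell^2)$, and
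\[
\cosh n\ell-\cos n\theta=2\sinh^2(n\ell/2)+2\sin^2(n\theta/2)\geq2n\ell\,|\sin(n\theta/2)|.
\]
So each such term changes by $O(\ell)$. The terms with $n\ell>1$ sum to $O(1)$. The two series thus differ by $O(1)$, and we conclude by summing over $i$.
\end{proof}

We now drop the assumption of flatness in the tubes.

\begin{prop}\label{spectralflow}
If $b$ is $K$-bounded, then
\[
\tfrac14\eta(\ast d)-\eta(D)-\SF\big(\Hess(0,0),\Hess(b,0)\big)+\frac{\CS(b)}{2\pi^2}=\sum_ir_{\gamma_i}\big(\varphi_i+x_i(b)\big)+O(\V).
\]
\end{prop}

\begin{proof}
On $T_\gamma$ let
\[
b_\gamma=\Big(\int_0^\rho(db)_{\rho\alpha}\,d\rho\Big)d\alpha+\Big(\int_0^\rho(db)_{\rho z}\,d\rho\Big)dz.
\]
This is the primitive of $db$ given by the radial retraction onto the core. It is smooth and vanishes on $\gamma$. The fields $\partial_\alpha$ and $\partial_z$ have lengths $\sinh\rho$ and $\cosh\rho$, and the integrals of these functions from $0$ to $\rho$ are bounded by their values at $\rho$. So $|b_\gamma|\leq2K$. Differentiating under the integral sign along $\partial_\alpha$ and $\partial_z$ shows in the same way that the derivatives of $b_\gamma$ are bounded on the outer collar.

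Let $\chi_\gamma$ be a radial cutoff with bounded derivatives, equal to $1$ on $T_\gamma(1)$ and supported in the interior of $T_\gamma$. Put $b'=b-\sum\chi_\gamma b_\gamma$. Then $|b-b'|\leq C$, and $b'$ satisfies the hypotheses of Proposition \ref{etaflat}. Let $x_i'$ be its twisting along $\gamma_i$. By (\ref{aps}) and Lemma \ref{count}, the left side of the desired formula, evaluated at $b'$, is $\sum r_{\gamma_i}(x_i')+O(\V)$. It remains to compare $b$ with $b'$.
\begin{itemize}
\item The spectral flow from $\Hess(b',0)$ to $\Hess(b,0)$ is $O(\V)$, by (\ref{sfbound}) and Lemma \ref{count}.
\item We have $\CS(b)-\CS(b')=\frac12\int(b-b')\wedge(db+db')=O(\vol(Y))$.
\item The form $b-b_{\gamma_i}$ is closed on the whole tube and equals $b'$ near the core. Hence
\[
\varphi_i+x_i(b)-x_i'=\frac1{2\pi}\int b_{\gamma_i}\wedge\omega_{\gamma_i}=O(A_{\gamma_i}/m_{\gamma_i}).
\]
By Lemma \ref{variation}, the values of $r_{\gamma_i}$ at $\varphi_i+x_i(b)$ and $x_i'$ differ by $O(A_{\gamma_i})$.\qedhere
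\end{itemize}
\end{proof}

\section{A perturbation which ties the grading to the action}\label{gradings}

For $x\in\R^k$ let $F(x)=\sum_i\tilde r_{\gamma_i}(\varphi_i+x_i)$, and write $x(b)=(x_1(b),\dots,x_k(b))$. We would like to add $-2\pi^2F(x(b))$ to $\mathcal L$. To obtain a cylinder function in the sense of \cite{KM}, choose a compactly supported cutoff $\chi$ on $\R^k$, equal to $1$ near the origin, and set
\[
f(b)=-2\pi^2\,\chi\big(x(b)/\Xi\big)\,F(x(b)).
\]
The $L^2$ gradient of $f$ is a linear combination of the forms $\ast\omega_{\gamma_i}$. For $\Xi$ large, the $i$th coefficient is $O(m_{\gamma_i})$ by Lemma \ref{variation}. These forms have disjoint supports and are $O(1/m_{\gamma_i})$. Therefore
\begin{equation}\label{gradf}
\text{$\mathrm{grad}\,f$ and each of its covariant derivatives are $O(1)$ pointwise,}
\end{equation}
uniformly in $Y$, $b$ and $\Xi$. Moreover the Hessian of $f$ has rank at most $k$.

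\begin{lemma}\label{apriori}
There is $K=K(\varepsilon)$ such that every critical point $(b,\psi)$ of $\mathcal L_f$ has $|\psi|\leq K$ and $b$ is $K$-bounded.
\end{lemma}

\begin{proof}
The equations say that $D_b\psi=0$, and that $\ast db+\mathrm{grad}\,f$ is the usual quadratic expression in $\psi$. The Weitzenb\"ock formula gives
\[
\Delta|\psi|^2\leq\big(3+2|\mathrm{grad}\,f|\big)|\psi|^2-|\psi|^4.
\]
By the maximum principle and (\ref{gradf}), $\psi$ is bounded, and hence so is $db$. Now lift to a unit ball in $\mathbb H^3$ and use radial gauge, in which $b$ is as regular as $db$. Interior estimates for the Dirac equation make $\psi$ more regular than $b$, and the curvature equation passes this gain to $db$. Iterating bounds any fixed number of derivatives.
\end{proof}

A bound on $\|db\|_{L^2}$ bounds $x(b)$ in terms of $Y$. So we can fix $\Xi$, depending on $Y$, so large that the cutoff equals $1$ whenever $\|db\|_{L^2}$ is at most any prescribed multiple of $\vol(Y)^{1/2}$. In particular it equals $1$ near the critical points. Choose the Banach space $\mathcal P$ to contain $f$.

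\begin{prop}\label{monotone}
There is $C=C(\varepsilon)$ such that, for every generic $\q\in\mathcal P$ close enough to $f$, all critical points $\mathfrak a$ of $\mathcal L_\q$ satisfy
\[
\Big|\gr(\mathfrak a)+\frac{\mathcal L_\q(\mathfrak a)}{2\pi^2}\Big|\leq C\,\V.
\]
\end{prop}

\begin{proof}
As $\q\to f$, critical points of $\mathcal L_\q$ subconverge smoothly, modulo gauge, to critical points of $\mathcal L_f$ \cite[Proposition 11.6.4]{KM}. At the latter $D_b\psi=0$. So for $\q$ close to $f$, every critical point $\mathfrak a=(b,\psi)$ satisfies the bounds of Lemma \ref{apriori} with $K+1$ in place of $K$, and
\begin{equation}\label{action}
\mathcal L_\q(\mathfrak a)=\CS(b)-2\pi^2F(x(b))+O(1).
\end{equation}
The operator $\Hess_\q(\mathfrak a)$ is obtained from $\Hess(b,0)$ by adding an operator of norm $O(1)$ and then the Hessian of $f$, which has rank at most $k$. By (\ref{sfbound}) and Lemma \ref{count}, the spectral flow between the two is $O(\V)$. Hence (\ref{grading}) and Proposition \ref{spectralflow} give
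\[
\gr(\mathfrak a)+\frac{\CS(b)}{2\pi^2}=\sum_ir_{\gamma_i}\big(\varphi_i+x_i(b)\big)+O(\V)=F(x(b))+O(\V).
\]
The last step uses Lemma \ref{variation} and $\sum A_{\gamma_i}\leq C\vol(Y)$. Combining this with (\ref{action}) proves the proposition.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofmain}

Fix $\q$ as in Proposition \ref{monotone}, and let $X$ be the Conley index of Theorem \ref{LMthm} for a large $\lambda$. We use the shifted degrees throughout. Put $w=-\mathcal L_{\q,\lambda}/2\pi^2$. This function increases along the flow. By Proposition \ref{monotone} there is $M=O(\V)$ such that
\begin{equation}\label{strip}
|\gr(\mathfrak a)-w(\mathfrak a)|\leq M\qquad\text{for every stationary orbit }\mathfrak a.
\end{equation}
The Morse decomposition of the flow filters $X$ by invariant subspaces. The successive quotients are the indices of the stationary orbits, taken in order of decreasing $w$. Let $X_t$ be the term of the filtration which accounts for the orbits with $w>t$, and let $X^t=X/X_t$. There are quotient maps $X\to X^t\to X^{t'}$ for $t'\leq t$. Denote by $X^t_{\mathrm{fix}}$ the fixed point set of $X^t$.

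\subsection{Localization}
Consider the three persistence modules
\[
\mathcal M(s)=\bigoplus_{s\leq n<s+2}\HMt_n(Y,\spin),\qquad\mathcal R(t)=\widetilde H_*(X^t_{\mathrm{fix}}),\qquad\mathcal B(s,t)=\bigoplus_{s\leq n<s+2}\widetilde H^{S^1}_n(X^t).
\]
The last one has two parameters. Decreasing $s$ acts by powers of $U$, decreasing $t$ acts by the quotient maps, and these actions commute. The barcode of $\mathcal M$ is that of $\HMt_*(Y,\spin)$, with endpoints moved by at most $2$. Put $M'=M+2$.

\begin{lemma}\label{localization}
There are natural isomorphisms $\mathcal B(s,t)\cong\mathcal M(s)$ for $s\leq t-M'$, and $\mathcal B(s,t)\cong\mathcal R(t)$ for $s\geq t+M'$.
\end{lemma}

\begin{proof}
By Theorem \ref{LMthm}(3), the Borel homology of the index of $\mathfrak a$ vanishes in degrees below $\gr(\mathfrak a)$. By (\ref{strip}), $\widetilde H^{S^1}_n(X_t)=0$ for $n<t-M$. So $X\to X^t$ induces an isomorphism in those degrees, which proves the first claim.

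Next, the Borel homology of the index of $\mathfrak a$, relative to its fixed point set, vanishes in degrees above $\gr(\mathfrak a)$. This is clear for $S^1_+\wedge S^n$. For $(\R^p\oplus\C^{p'})^+$ it is the homology of $\mathbb{CP}^{p'-1}$ shifted up by $p+1$. By (\ref{strip}) and the exact sequences of the filtration, $H^{S^1}_n(X^t,X^t_{\mathrm{fix}})=0$ for $n>t+M$. In these degrees, therefore,
\[
\widetilde H^{S^1}_n(X^t)\cong\widetilde H^{S^1}_n(X^t_{\mathrm{fix}})=\bigoplus_{j\geq0}\widetilde H_{n-2j}(X^t_{\mathrm{fix}}).
\]
Since $p\leq p+2p'$, the homology of $X^t_{\mathrm{fix}}$ vanishes above degree $t+M$. So the right side is all of this homology in degrees congruent to $n$ modulo $2$, and $U$ acts on it as the identity. Summing over two consecutive degrees proves the second claim.
\end{proof}

The structure maps of $\mathcal B$ now give
\begin{gather*}
\mathcal M(s)\cong\mathcal B(s,s+M')\longrightarrow\mathcal B(s,s-M')\cong\mathcal R(s-M'),\\
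\mathcal R(t)\cong\mathcal B(t+M',t)\longrightarrow\mathcal B(t-M',t)\cong\mathcal M(t-M').
\end{gather*}
Their composites are the structure maps of $\mathcal M$ and $\mathcal R$. Thus $\mathcal M$ and $\mathcal R$ are $M'$-interleaved.

\subsection{The reducible locus}
By Theorem \ref{LMthm}(4), the flow on the fixed point set is the upward gradient flow of $\Phi=-\mathcal L_\q|_{E_\lambda}/2\pi^2$. This function is a nondegenerate quadratic form plus a bounded function. The gradient of the latter is bounded in the relevant Sobolev norm, independently of $\lambda$. Hence all bounded trajectories lie in the ball defining $X$, provided that ball was chosen large. It follows that $P_\Phi(t)$ is the Conley homology of the part of the invariant set on which $\Phi\leq t$. The module $\mathcal R(t)$ is defined in the same way from the Lyapunov function $w$, which converges uniformly to $\Phi$. So for $\lambda$ large, $\mathcal R$ and $P_\Phi$ are $1$-interleaved.

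Let
\[
\Phi_\lambda(b)=-\frac{\CS(b)}{2\pi^2}+F(x(b)),\qquad b\in E_\lambda.
\]
For $\q$ close to $f$ and $\Xi$ large, Lemma \ref{generating}(1) shows that $P_\Phi$ and $P_{\Phi_\lambda}$ are $1$-interleaved. Indeed, by (\ref{gradf}) the region in that lemma is contained in a set $\{\|db\|_{L^2}\leq C\vol(Y)^{1/2}\}$, where the cutoff equals $1$.

Now apply Lemma \ref{generating}(2) to $\Phi_\lambda$. The operator of its quadratic part is $-\ast d/2\pi^2$. The transpose of $x$ sends $y$ to the projection of $\frac1{2\pi}\sum y_i\ast\omega_{\gamma_i}$ onto $E_\lambda$. The forms $\ast\omega_{\gamma_i}$ are coexact because $b_1(Y)=0$. By (\ref{linking}), the associated matrix $\Sigma_\lambda$ converges to $-\frac12\Lambda$ as $\lambda\to\infty$.

On the other hand, consider the function $\widetilde W(y)=F(\Lambda y)-\langle\Lambda y,y\rangle$ on $V=\R^k/\ker\Lambda$. Its quadratic part has operator $-2\Lambda$ and its linear map is $\Lambda$, so its associated matrix is exactly $-\frac12\Lambda$. Hence $P_{\Phi_\lambda}$ and $P_{\widetilde W}$ are $1$-interleaved for $\lambda$ large. Finally, $|\widetilde W-W|\leq C\sum A_{\gamma_i}\leq C\vol(Y)$ by Lemma \ref{variation}.

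Composing the interleavings, we find that $\mathcal M$ and $P_W$ are $O(\V)$-interleaved. Both have finite dimensional terms, the second because $W$ is real analytic and quadratic at infinity. The stability theorem shows that their barcodes are $O(\V)$-close. The two half-lines must be matched with each other, which gives the formula for $h$. This proves Theorem \ref{main}.\qed

\begin{remark}
Here is an informal check of the signs. Let $Y$ be $\pm1$ surgery on a knot with $N\gg0$, and suppose the core is the only short geodesic. Then $\theta\approx2\pi/N$ and $\Lambda\approx\mp1$. By Example \ref{parabola}, $r_\gamma$ ranges roughly over $[-N/4,0]$. The theorem gives $-2h\approx-N/4$ for $+1$ surgery and $-2h\approx0$ for $-1$ surgery. This agrees with the known correction terms of surgeries on the positive torus knot $T_{p,q}$, for which the role of $N$ is played by $pq$. The two manifolds have nearly the same phase function, and are told apart by the sign of $\Lambda$.
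\end{remark}

\section{Applications}\label{applications}

\subsection{Proof of Corollary \ref{reduced}}
Write $O=O_\gamma$ and $L=\Lambda_{ii}$; we may assume $L\neq0$. In (\ref{defW}), replace each $r_{\gamma_j}$ with $j\neq i$ by its minimum. This changes $W$ by at most $\sum_{j\neq i}O_{\gamma_j}$. The new function is a quadratic form plus a function of the single linear functional $(\Lambda y)_i$. By Lemma \ref{generating}(2), it has the same persistence module as
\[
W_1(x)=r_\gamma(\varphi_i+x)-x^2/L+\text{const},\qquad x\in\R.
\]

Suppose $L>0$. Divide $\R$ into intervals of length one whose endpoints are minima of $r_\gamma(\varphi_i+\cdot)$. At least $LO/2-2$ of them lie in $\{|x|\leq LO/4\}$, and on each of these $x^2/L$ varies by at most $O/2$. So on each of them the maximum of $W_1$ exceeds both boundary values by at least $O/2$. The component of the superlevel set born at this maximum stays inside the interval while the level drops by $O/2$. Hence the barcode of $W_1$ has at least $LO/2-3$ bounded intervals of length at least $O/2$. If $L<0$, the same argument applies to the components of the sublevel sets, which compute $H_1(\R,\{W_1>t\})$ by duality.

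If the constant in the hypothesis is large, Theorem \ref{main} matches each of these intervals with one of length at least $O/4$ in the barcode of $\HMt_*(Y,\spin)$. So $\HMred(Y,\spin)$ has at least $|L|O/2-3$ cyclic summands of dimension at least $O/8$.\qed

\subsection{Proof of Corollary \ref{knots}}
We choose a surgery on $K$ for which $W$ is almost a quadratic form. Let $a$ be the area of the maximal cusp torus. Then $c\leq a\leq2\vol(K)$ and $1\leq|\mu|\leq6$; see \cite{DJLT}. The normalized length $L$ of the slope $p\mu+\lambda$ satisfies
\[
L^2=\frac{(p-N)^2|\mu|^2}{a}+\frac a{|\mu|^2}.
\]
Let $L_0$ be a large universal constant, and choose an integer $p$ with $L_0\sqrt a\leq p-N\leq L_0\sqrt a+1$. Then $L_0^2\leq L^2\leq C\vol(K)$ and $p-N\leq C\vol(K)$.

By the effective Dehn filling theorems \cite{HK,FPS}, for $L_0$ large the manifold $Y=S^3_p(K)$ is hyperbolic with $\vol(Y)<\vol(K)$. Its core is a geodesic $\gamma$ whose length is comparable to $L^{-2}$. Every other primitive geodesic has length at least $\min(\varepsilon_1/2,c)$ for a universal $c$. Take $\varepsilon$ smaller than this number. Then $\gamma$ is the only possible short geodesic, and $\V(Y)\leq C\vol(K)$. If $\gamma$ is short, Lemma \ref{variation} gives
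\[
\sup|r_\gamma|\leq Cm=C\sqrt{A/\ell}\leq C\vol(K).
\]
So $W$ is within $C\vol(K)$ of a quadratic form, whose minimax value is $0$. By Theorem \ref{main}, $|h(Y,\spin)|\leq C\vol(K)$ for every $\spin$.

Take $\F=\ZZ/2$. Under the isomorphism with Heegaard Floer homology \cite{KLT}, $-2h$ is the correction term $d$, as recalled in \cite{LL2}. By \cite{NW}, for $0\leq i\leq p/2$,
\[
d(S^3_p(K),i)=\frac{(p-2i)^2}{4p}-\frac14-2V_i(K).
\]
Since $V_i(K)$ is nonnegative and nonincreasing in $i$, it follows that
\[
V_i(K)=\frac{\max(p-2i,0)^2}{8p}+O(\vol(K))\qquad\text{for all }i\geq0.
\]
The main term is $\frac18$-Lipschitz in $p$, so we may replace $p$ by $N$. The bound on the slice genus follows because $V_i(K)=0$ for $i\geq g_4(K)$ \cite{Ras}.\qed

\end{document}
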